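\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cS}{\mathcal{S}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The helical maximal function in all dimensions]{Sharp $L^p$ and $L^p-L^q$ bounds for the helical maximal function in all dimensions via broad estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the maximal operator associated with the dilates of a smooth non-degenerate curve in $\R^n$ is bounded on $L^p$ if and only if $p>n$. This was known for $n\le 4$. We also determine, up to the boundary, the $L^p-L^q$ mapping properties of its local version in every dimension. Both results follow from local smoothing estimates relative to $n$-dimensional measures, obtained by a broad-narrow analysis.
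\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and let $\gamma:[-1,1]\to\R^n$ be a smooth curve which is \emph{non-degenerate}, meaning that $\det(\gamma',\dots,\gamma^{(n)})$ does not vanish. Fix a non-negative $\chi\in C_c^\infty((-1,1))$, not identically zero, and consider the averages
$$
A_tf(x):=\int f(x-t\gamma(s))\chi(s)\ud s .
$$
The \emph{helical maximal function} and its local version are
$$
M_\gamma f:=\sup_{t>0}|A_tf|,\qquad M_\gamma^{\mathrm{loc}}f:=\sup_{1\le t\le 2}|A_tf| .
$$

If $\gamma$ is a circle, $A_t$ can be expressed through the half-wave propagator, and Bourgain's theorem \cite{Bourgain} that $M_\gamma$ is bounded for $p>2$ follows from local smoothing for the wave equation \cite{MSS}. Schlag and Sogge \cite{SS} introduced $L^p-L^q$ local smoothing estimates in order to study $M^{\mathrm{loc}}_\gamma$. Beltran and Saari \cite{BS} proved such estimates for the wave equation in higher dimensions, by interpolating a broad $L^2$ bound with a consequence of decoupling and rescaling the narrow part. Up to endpoints, the wave equation problem is now covered by \cite{GWZ} in the plane and by the proof of Sogge's conjecture announced in \cite{OpenAI}. For curves in higher dimensions, the analogue of Bourgain's theorem has remained open.

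\begin{conjecture}[Helical maximal conjecture]\label{conj}
The operator $M_\gamma$ is bounded on $L^p(\R^n)$ if and only if $p>n$.
\end{conjecture}

For $n=3$, the first bounds are due to Pramanik and Seeger \cite{PS}, and the conjecture was proved by Beltran, Guo, Hickman and Seeger \cite{BGHS} and by Ko, Lee and Oh \cite{KLO1}. For $n\ge4$, the latter authors obtained the range $p>2(n-1)$ in \cite{KLO2}. Gan, Maldague and Oh \cite{GMO} proved the sharp $L^p$ local smoothing estimates for $A_t$. These give $p>2(n-2)$ and settle the case $n=4$. Since they are sharp, the usual passage from local smoothing to maximal estimates by Sobolev embedding in $t$ cannot give the conjecture for $n\ge5$. Oh and Woo \cite{OW} have recently improved the range in those dimensions, using a multilinear restriction estimate for a cone.

Our first result gives the full range.

\begin{theorem}\label{thm:Lp}
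Conjecture \ref{conj} holds for all $n\ge2$.
\end{theorem}

The second result concerns $L^p$-improving estimates. Let $\mathfrak T_n$ be the closed triangle with vertices
$$
Q_0=(0,0),\qquad Q_1=\Big(\frac1n,\frac1n\Big),\qquad Q_2=\Big(\frac{2}{3n-1},\frac{2(n-1)}{n(3n-1)}\Big).
$$

\begin{theorem}\label{thm:LpLq}
Let $n\ge2$. The operator $M^{\mathrm{loc}}_\gamma$ maps $L^p(\R^n)$ to $L^q(\R^n)$ if $(1/p,1/q)$ lies in the interior of $\mathfrak T_n$. It does not if $(1/p,1/q)\notin\mathfrak T_n$.
\end{theorem}

This is due to Schlag \cite{Schlag} for $n=2$ and to Beltran, Duncan and Hickman \cite{BDH} for $n=3$. To our knowledge it is new for all $n\ge4$. We do not treat the two off-diagonal edges of $\mathfrak T_n$.

Both theorems come from a local smoothing estimate in which Lebesgue measure is replaced by a measure of one dimension less. We call a Borel measure $\mu$ on $\R^{n+1}$ \emph{$n$-dimensional} if $\mu(B(z,R))\le R^n$ for all $z$ and all $R>0$. We write $P_\lambda$ for a smooth projection to frequencies $|\xi|\sim\lambda$.

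\begin{theorem}\label{thm:measure}
Suppose that $n<p=q<\infty$, or that $(1/p,1/q)$ lies in the interior of $\mathfrak T_n$. There is $\sigma>0$ such that
$$
\Big(\int|A_tP_\lambda f(x)|^q\ud\mu(x,t)\Big)^{1/q}\lesssim\lambda^{-\sigma}\|f\|_{L^p(\R^n)}
$$
for all $\lambda\ge1$ and all $n$-dimensional measures $\mu$ supported in $\R^n\times[1,2]$.
\end{theorem}

The outline of the proof is that of \cite{BS}, and goes back to Bourgain and Guth \cite{BG}. It was applied to weighted estimates for curves in $\R^3$ in \cite{KLO1}. Brascamp--Lieb inequalities for osculating spaces were used in \cite{BDG}, and a restriction estimate of Brascamp--Lieb type is used for the present problem in \cite{OW}. Two further ideas lead to the sharp exponents.

First, we sort the frequencies $\xi$ according to the Newton polygon of the phase $s\mapsto\xi\cdot\gamma(s)$ at a stationary point. The space-time Fourier support of each piece lies close to a Lipschitz graph of codimension $i$ for \emph{every} $1\le i\le n-1$, at a resolution depending on $i$. Using all these graphs, each at its own spatial scales, gives a broad $L^2(\mu)$ estimate which gains from the sparseness of $\mu$ (Proposition \ref{prop:L2}).

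Second, a corner $L$ of the polygon comes with its own decoupling exponent $L(L+1)$. We therefore interpolate once for each corner, and use the broad $L^2$ estimate anew each time (Proposition \ref{prop:interp}).

The only deep input is the decoupling theorem for the moment curve \cite{BDG}. We do not use \cite{GMO} or \cite{OpenAI}.

\subsubsection*{Structure of the paper}
In \S\ref{sec:initial} we reduce matters to Theorem \ref{thm:key}, a decoupling inequality relative to $n$-dimensional measures. In \S\ref{sec:dec} we derive what we need from \cite{BDG}. The broad estimates are proved in \S\ref{sec:broad} and rescaled in \S\ref{sec:rescale}. The proofs are completed in \S\ref{sec:proof}.

\subsubsection*{Notation}
Throughout, $N:=n+1$ and $p_L:=L(L+1)$. We fix an even function $\eta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and $P_\lambda$ has multiplier $\eta(|\xi|/\lambda)-\eta(2|\xi|/\lambda)$. A norm $\|\cdot\|_r$ of a function refers to Lebesgue measure. Implicit constants may depend on $n$, the curve, $\chi$, the Lebesgue exponents, and the parameters $\varepsilon$, $D$, $K$ introduced below. They never depend on $\lambda$, on $\mu$, or on the type $\Lambda$ of Definition \ref{def:type}. All estimates are a priori estimates for Schwartz functions.

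We use the following form of Bernstein's inequality. If $\mu$ is $n$-dimensional, $p\le q$, and $u$ is a function on $\R^N$ with $\supp\widehat u\subseteq B(0,\lambda)$, then
\begin{equation}\label{eq:bern}
\|u\|_{L^q(\mu)}\lesssim\lambda^{N/p-n/q}\|u\|_p .
\end{equation}
For $p=q$ this follows from $|u|^p\lesssim|u|^p*\lambda^N(1+\lambda|\cdot|)^{-N-1}$, and the general case follows by H\"older's inequality from the usual $L^\infty$ bound.

\section{Initial reductions}\label{sec:initial}

\subsection{Types and systems}
Let $v:[-1,1]\to\R^N$ be a curve with $\det(v,v',\dots,v^{(n)})\ne0$. In the application $v=(\gamma,1)$. In this subsection and in \S\ref{sec:dec}, constants depend on $v$ only through an upper bound for $\|v\|_{C^{n+1}}$ and a lower bound for the modulus of this determinant. For $\zeta\in\R^N$ put
$$
\zeta_j(s):=\langle\zeta,v^{(j)}(s)\rangle .
$$
Then $\frac{\mathrm d}{\mathrm ds}\zeta_j=\zeta_{j+1}$, and $|\zeta|\sim\max_{0\le j\le n}|\zeta_j(s)|$ for each $s$.

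\begin{definition}\label{def:type}
A \emph{type} is a sequence $\Lambda=(\lambda_0,\dots,\lambda_n)$ of positive numbers whose ratios $\kappa_j:=\lambda_{j-1}/\lambda_j$ satisfy
$$
\kappa_1=\kappa_2\le\kappa_3\le\dots\le\kappa_n\le1 .
$$
We set $\kappa_{n+1}:=1$, $\lambda_{n+1}:=\lambda_n$ and $\rho_L:=\kappa_{L+1}/\kappa_L$ for $2\le L\le n$. We call $L$ a \emph{corner} if $\rho_L>1$. For $D\ge1$, let $\Omega_D(s)$ be the set of $\zeta\in\R^N$ such that
$$
|\zeta_j(s)|\le D\lambda_j\ \text{ for } 0\le j\le n,\qquad |\zeta_L(s)|\ge\lambda_L/D\ \text{ for every corner }L .
$$
A \emph{$(\Lambda,D)$-system} is a family $\bu=(u_s)_{s\in\cS}$ of functions on $\R^N$, where the \emph{index set} $\cS\subset[-1,1]$ is $\kappa_1/D$-separated and $\supp\widehat{u_s}\subseteq\Omega_D(s)$. We write
$$
u:=\sum_{s\in\cS}u_s,\qquad\|\bu\|_r:=\Big(\sum_{s\in\cS}\|u_s\|_r^r\Big)^{1/r}.
$$
\end{definition}

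Note that
\begin{equation}\label{eq:rho}
\kappa_1^{-1}=\prod_{L=2}^n\rho_L,\qquad\frac{\lambda_n}{\lambda_0}=\prod_{L=2}^n\rho_L^{L}.
\end{equation}
If $\zeta\in\Omega_D(s)$ and $|s-s'|\le h$, then Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\zeta_j(s')|\le CD\max_{j\le l\le n+1}\lambda_lh^{l-j},\qquad0\le j\le n+1,
\end{equation}
with $C$ independent of $D$. The sequence $l\mapsto\lambda_lh^l$ increases from $l-1$ to $l$ exactly when $h>\kappa_l$.

\begin{lemma}\label{lem:geom}
There is $C_D\ge4D$ such that the following holds, with $h=|s-s'|$.
\begin{enumerate}[i)]
\item If $h\le\kappa_1/C_D$, then $\Omega_D(s)\subseteq\Omega_{C_D}(s')$.
\item If
\begin{equation}\label{eq:gap}
C_D\kappa_L\le h\le\kappa_{L+1}/C_D\quad\text{for some }2\le L\le n,
\end{equation}
then $|(\zeta-\zeta')_{L-1}(s')|\gtrsim\lambda_Lh$ for all $\zeta\in\Omega_D(s)$ and $\zeta'\in\Omega_D(s')$.
\item Call a set \emph{sparse} if the distance between any two of its distinct points satisfies \eqref{eq:gap}. Every $\kappa_1/D$-separated subset of $[-1,1]$ is a union of $O_D(1)$ sparse sets.
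\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\Omega_D(s)$, let $L$ be a corner and suppose $h\le\kappa_{L+1}/C_D$. By \eqref{eq:taylor}, $|\zeta_{L+1}|\le CD\lambda_{L+1}$ between $s$ and $s'$. Hence $\zeta_L$ varies by at most $CD\lambda_L/C_D$ there. If $C_D$ is large, $\zeta_L$ keeps its sign and $|\zeta_L|\ge\lambda_L/(2D)$ between $s$ and $s'$. Together with \eqref{eq:taylor}, this gives i).

In ii), $L$ is necessarily a corner, and integrating $\zeta_L$ gives
$$
|(\zeta-\zeta')_{L-1}(s')|\ge\frac{\lambda_Lh}{2D}-2D\lambda_{L-1}.
$$
This suffices, as $\lambda_{L-1}=\lambda_L\kappa_L\le\lambda_Lh/C_D$.

For iii), fix $2\le l\le n+1$, partition $\R$ into intervals of length $\kappa_l/C_D$, and colour them periodically with $\lceil C_D^2\rceil+1$ colours. Suppose that two distinct points of the set have the same colour for every $l$. For each $l$, their distance satisfies $h\le\kappa_l/C_D$ or $h\ge C_D\kappa_l$. The second alternative holds for $l=2$ and the first for $l=n+1$. This implies \eqref{eq:gap}.
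\end{proof}

In particular, the sets $\Omega_D(s)$ are pairwise disjoint when $s$ ranges over a sparse set. The main estimate of the paper is the following.

\begin{theorem}\label{thm:key}
Let $(1/p,1/q)\in\{Q_1,Q_2\}$, $D\ge1$ and $\varepsilon>0$. For every type $\Lambda$, every $(\Lambda,D)$-system $\bu$ and every $n$-dimensional measure $\mu$,
$$
\|u\|_{L^{q,\infty}(\mu)}\lesssim\kappa_1^{-1-\varepsilon}\lambda_0^{N/p-n/q}\|\bu\|_p .
$$
\end{theorem}

\subsection{Decomposition of the averaging operator}
Let $v=(\gamma,1)$. Fix a Schwartz function $\psi$ on $\R$ with $|\psi|\ge1$ on $[1,2]$ and $\supp\widehat\psi\subseteq[-1,1]$.

\begin{proposition}\label{prop:decomp}
Let $\lambda\ge1$ and $0<\varepsilon<1$. On $\R^n\times[1,2]$, the function $\psi(t)A_tP_\lambda f(x)$ is the sum of an error term of size
$$
O\big(\lambda^{-1}|f|*(1+|\cdot|)^{-n-1}(x)\big)
$$
and of $O((\log2\lambda)^n)$ functions $u$. Each $u$ is the sum of a $(\Lambda,D)$-system with $D=O(1)$, $\lambda_0=\lambda^\varepsilon$, $\lambda_n\sim\lambda$ and
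\begin{equation}\label{eq:pieces}
\|\bu\|_r\lesssim\kappa_1\|f\|_r,\qquad2\le r<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Write $\lambda_0=\lambda^\varepsilon$ and $\xi_j=\xi_j(s)=\xi\cdot\gamma^{(j)}(s)$ for $j\ge1$. For a symbol $a(\xi,s)$ let
$$
\mathcal A[a](x,t):=\frac{\psi(t)}{(2\pi)^n}\iint e^{i\xi\cdot(x-t\gamma(s))}a(\xi,s)\chi(s)\widehat{P_\lambda f}(\xi)\ud s\ud\xi .
$$
We first remove the non-stationary part, given by
$$
a_{\mathrm{ns}}(\xi,s):=\eta(\lambda_0/\xi_1)\prod_{j=2}^n\eta\big(\lambda_0^{j-1}\xi_j/\xi_1^j\big),
$$
which is taken to be $0$ when $\xi_1=0$. On its support, $h:=\lambda_0/|\xi_1|\le2$ and $|\xi_j|\le2\lambda_0h^{-j}$ for $j\le n$. Since $|\xi|\sim\max_{j\le n}|\xi_j|$, also $|\xi_j|\lesssim_j\lambda_0h^{-j}$ for $j>n$. Thus each $s$-derivative of $a_{\mathrm{ns}}$, $\chi$ or $1/\xi_1$ costs $O(h^{-1})$. For $1\le t\le2$, each integration by parts in $s$ therefore gains $(h|\xi_1|)^{-1}=\lambda^{-\varepsilon}$. The same holds after differentiating in $\xi$. So $\mathcal A[a_{\mathrm{ns}}]$ is an admissible error term.

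Let $\beta_0(y):=\eta(y/\lambda_0)$ and $\beta_l(y):=\beta_0(2^{-l}y)-\beta_0(2^{1-l}y)$ for $l\ge1$. For a tuple $\mathbf l=(l_2,\dots,l_n)$ of non-negative integers put
$$
a_{\mathbf l}(\xi,s):=(1-a_{\mathrm{ns}}(\xi,s))\prod_{j=2}^n\beta_{l_j}(\xi_j).
$$
Only $O((\log 2\lambda)^n)$ tuples contribute. Define $\Lambda$ by letting $j\mapsto\log_2(\lambda_j/\lambda_0)$ be the least non-decreasing concave majorant of $(0,0,l_2,\dots,l_n)$. If $\kappa_L<\kappa_{L+1}$, the majorant is positive at $L$ and agrees with the sequence there. Hence $L\ge2$, $l_L\ge1$ and $\lambda_L=2^{l_L}\lambda_0$. In particular, $\Lambda$ is a type. Also $\lambda_1=\lambda_0\max_j2^{l_j/j}$.

On the support of $\prod_j\beta_{l_j}(\xi_j)$, the function $1-a_{\mathrm{ns}}$ vanishes for $|\xi_1|>2\lambda_1$ and equals $1$ for $|\xi_1|\le\lambda_1/4$. It follows that $a_{\mathbf l}(\cdot,s)$ is a compactly supported function of the variables $\xi_1/\lambda_1$ and $\xi_j/(2^{l_j}\lambda_0)$, $2\le j\le n$, with uniformly bounded support and derivatives. Its inverse Fourier transform thus has $L^1$ norm $O(1)$. Moreover, if $a_{\mathbf l}(\xi,s)\ne0$ and $|\tau+\xi\cdot\gamma(s)|\le1$, then $(\xi,\tau)\in\Omega_2(s)$. If $\mathbf l$ contributes, then $\lambda_n\sim\lambda$.

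Partition $[-1,1]$ into intervals $\theta$ of length $\kappa_1/C_2$, the last one possibly shorter, with $C_2$ as in Lemma \ref{lem:geom}. Index the function $\mathcal A[a_{\mathbf l}1_\theta]$ by the left endpoint $s_\theta$ of $\theta$. By Lemma \ref{lem:geom} i), these functions form a $(\Lambda,C_2)$-system with sum $\mathcal A[a_{\mathbf l}]$.

Clearly $\|\mathcal A[a_{\mathbf l}1_\theta]\|_\infty\lesssim\kappa_1\|f\|_\infty$. For $\zeta=(\xi,\tau)$ and $L\ge2$, the quantity $\zeta_{L-1}(s)$ does not depend on $\tau$. By Lemma \ref{lem:geom} ii) and iii), each $\xi$ therefore lies in the projection of $O(1)$ of the sets $\Omega_{C_2}(s_\theta)$. Plancherel's theorem gives \eqref{eq:pieces} for $r=2$, and interpolation gives the other cases.
\end{proof}

\section{Decoupling}\label{sec:dec}

Let $g(x)=(x,x^2/2!,\dots,x^L/L!)$. We use the theorem of Bourgain, Demeter and Guth in the following form.

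\begin{theorem}[\cite{BDG}; see also \cite{GLYZ}]\label{thm:BDG}
Let $r\ge p_L$, $C\ge1$ and $\varepsilon>0$. Let $x$ range over a $K^{-1}$-separated subset of $[-1,1]$, and let $F_x$ be functions on $\R^L$ with Fourier support in
$$
\Big\{g(x)+\sum_{k=1}^Lc_kg^{(k)}(x):|c_k|\le CK^{-k}\Big\}.
$$
Then, with a constant independent of $K\ge1$,
$$
\Big\|\sum_xF_x\Big\|_r^r\le C_{r,C,\varepsilon}K^{r-1-p_L/2+\varepsilon}\sum_x\|F_x\|_r^r .
$$
\end{theorem}

For $r=p_L$ this is $\ell^2$ decoupling followed by H\"older's inequality. Larger $r$ follow by interpolation with $r=\infty$.

If $L$ is the smallest corner of $\Lambda$, let $\Lambda'$ be the type with $\lambda_n'=\lambda_n$ and $\kappa_j'=\max\{\kappa_j,\kappa_{L+1}\}$. Then $\rho'_L=1$ and the other $\rho_l$ are unchanged. Also $\lambda_j'\ge\lambda_j$, with equality for $j\ge L$. The next lemma is proved by the iteration of \cite{PS}; related statements appear in \cite{BGHS2,KLO2}.

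\begin{lemma}\label{lem:dec}
Let $L$ be the smallest corner of $\Lambda$, let $r\ge p_L$ and $\varepsilon>0$. Let $\bu$ be a $(\Lambda,D)$-system whose index set lies in a closed interval. Then there is a $(\Lambda',C_D)$-system $\bu'$ with index set in the same interval and with the same sum, such that
$$
\|\bu'\|_r^r\lesssim\rho_L^{r-1-p_L/2+\varepsilon}\|\bu\|_r^r .
$$
\end{lemma}

\begin{proof}
Partition the interval into pieces $I$ of length $\kappa_{L+1}/C_D$, the last one possibly shorter, and index $u_I:=\sum_{s\in\cS\cap I}u_s$ by the left endpoint of $I$. By Lemma \ref{lem:geom} i) for $\Lambda'$, this gives a $(\Lambda',C_D)$-system. It remains to bound $\|u_I\|_r^r$.

Fix a large integer $K$, and then a constant $K_1$ which is large in terms of $K$ and $D$. Splitting $I$ into $O(1)$ parts, we may assume $|I|\le\kappa_{L+1}/K_1$. Splitting each $u_s$ by $O(1)$ smooth multipliers in the variable $\zeta_L(s)/\lambda_L$, we may assume that there is a number $a$, independent of $s$, with $|a|\sim_D\lambda_L$ and $|\zeta_L(s)-a|\le K^{-L}|a|$ on $\supp\widehat{u_s}$. By \eqref{eq:taylor}, for $\zeta\in\supp\widehat{u_s}$ we then have $|\zeta_L-a|\le2K^{-L}|a|$ on all of $I$.

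Let $J=[s_0,s_0+\ell]\subseteq I$ with $\ell\ge K_1\kappa_1$. For $s\in\cS\cap J$ and $\zeta\in\supp\widehat{u_s}$, put $x=(s_0-s)/\ell\in[-1,0]$. Taylor expansion about $s$ gives
$$
\Big(\frac{\zeta_{L-k}(s_0)}{a\ell^k}\Big)_{k=1}^L=g(x)+\sum_{k=1}^L\frac{\zeta_{L-k}(s)}{a\ell^k}\,g^{(k)}(x)+O(K^{-L}),
$$
with an absolute constant in the error. As $L$ is the smallest corner, $\lambda_{L-k}=\lambda_L\kappa_1^k$. So the coefficient of $g^{(k)}(x)$ is at most $K^{-k}$ in modulus.

The left-hand side is a surjective linear function of $\zeta$. After a linear change of variables, Theorem \ref{thm:BDG} and Fubini's theorem give
$$
\|u_J\|_r^r\le C_{r,\varepsilon}K^{r-1-p_L/2+\varepsilon/2}\sum_{J'}\|u_{J'}\|_r^r,
$$
where $J'$ ranges over a partition of $J$ into $K$ equal parts. Choose $K$ so that $C_{r,\varepsilon}\le K^{\varepsilon/2}$. Iterate until the intervals are shorter than $K_1\kappa_1$, which takes at most $\log_K\rho_L$ steps. Each remaining interval contains $O(1)$ points of $\cS$, and the triangle inequality finishes the proof.
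\end{proof}

We apply the lemma to each corner in turn. Since $1+p_L/2\ge2L$, \eqref{eq:rho} gives the following bound.

\begin{corollary}\label{cor:dec}
Let $r=p_n$ and $\varepsilon>0$. Every $(\Lambda,D)$-system satisfies
$$
\|u\|_r^r\lesssim\kappa_1^{-r-\varepsilon}(\lambda_0/\lambda_n)^2\|\bu\|_r^r .
$$
\end{corollary}

\section{Broad estimates}\label{sec:broad}

Let $v_\circ(s)=(1,s,\dots,s^n/n!)$ and $m:=N^4$, and fix $K\ge2$. We call $(\Lambda,D)$-systems $\bu^1,\dots,\bu^m$ \emph{transverse} if their index sets lie in closed subintervals of $[-1,1]$ at mutual distances at least $1/K$. We then write
$$
\Br:=\prod_{k=1}^m|u^k|^{1/m}.
$$
The propositions in this section hold, with uniform constants, for all curves with $\|v-v_\circ\|_{C^{n+1}}\le\delta$. Here $\delta>0$ depends on $D$, $K$ and $\varepsilon$.

\subsection{Brascamp--Lieb inequalities}
For $1\le i\le n-1$ let
$$
W^i(s):=\mathrm{span}\{v_\circ(s),\dots,v_\circ^{(i-1)}(s)\},\qquad r_i:=\frac N{N-i}.
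$$

\begin{lemma}\label{lem:BL}
Let $s_1,\dots,s_m\in[-1,1]$ be $1/K$-separated, and let $\pi_k$ be the orthogonal projection onto $W^i(s_k)^\perp$. For all non-negative $F_k$ on $W^i(s_k)^\perp$,
$$
\int_{\R^N}\prod_{k=1}^m(F_k\circ\pi_k)^{r_i/m}\lesssim_K\prod_{k=1}^m\Big(\int F_k\Big)^{r_i/m}.
$$
\end{lemma}

\begin{proof}
The scaling condition $\sum_k(r_i/m)(N-i)=N$ holds. By the finiteness criterion of \cite{BCCT}, the inequality holds with a finite constant if
\begin{equation}\label{eq:BLcond}
\frac1m\sum_{k=1}^m\dim(U\cap W^i(s_k))\le\frac{id}N
\end{equation}
for every subspace $U$ of dimension $0<d<N$. The functions $\langle\zeta,v_\circ(\cdot)\rangle$, $\zeta\in U^\perp$, form an $(N-d)$-dimensional space of polynomials of degree at most $n$. Its Wronskian is a non-zero polynomial of degree at most $N^2$. Away from the zeros of the Wronskian, $v_\circ(s),\dots,v_\circ^{(N-d-1)}(s)$ are independent modulo $U$, so
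$$
\dim(U\cap W^i(s))=\max\{0,i+d-N\}\le\frac{id-1}N .
$$
The zeros contribute at most $N^3/m=1/N$ to the left-hand side of \eqref{eq:BLcond}, which proves \eqref{eq:BLcond}. The Brascamp--Lieb constant is locally bounded on the set where it is finite \cite[Theorem 1.1]{BBFL}. By compactness, it is bounded in terms of $K$.
\end{proof}

Let $w(z)=(1+|z|)^{-N-1}$ and $w_R=R^{-N}w(\cdot/R)$. Given $u^1,\dots,u^m$, put
$$
G_R:=\prod_{k=1}^m\big(|u^k|^2*w_R\big)^{1/m}.
$$
The values of $G_R$ on a cube of side $R$ are comparable. The next lemma passes from one scale to a larger one, in the manner of \cite{Guth,BBFL}.

\begin{lemma}\label{lem:step}
Let $s_k$ be as in Lemma \ref{lem:BL}, and let $\Pi_k$ be the orthogonal projection onto $W^i(s_k)$. Let $R>0$ and $K_1\ge2$. Suppose that for each $k$,
$$
|\Pi_k(\zeta-\zeta')|\le\frac{C_0}{K_1R}\quad\text{whenever }\zeta,\zeta'\in\supp\widehat{u^k}\text{ and }|\zeta-\zeta'|\le\frac{2N}R .
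$$
Then every cube $B$ of side $K_1R$ satisfies
$$
\Big(\frac1{|B|}\int_BG_R^{r_i}\Big)^{1/r_i}\le C_1\inf_BG_{K_1R},
$$
where $C_1$ depends only on $n$, $K$ and $C_0$.
\end{lemma}

\begin{proof}
We may assume that $R=1$ and that $B$ is centred at the origin. Fix $k$ and write $u=u^k$ and $W=W^i(s_k)$. Decompose $u=\sum_{\nu\in\Z^N}u_\nu$ by a smooth translation invariant partition of unity in frequency, with $\supp\widehat{u_\nu}\subseteq\nu+[-1,1]^N$. Then
$$
|u|^2*w\lesssim\sum_\nu|u_\nu|^2*w\lesssim|u|^2*w .
$$
The first bound holds because $w$ is comparable to a function with compact Fourier support. The second follows from Bessel's inequality, which gives $\sum_\nu|u_\nu|^2\lesssim|u|^2*w$.

By hypothesis, $\Pi_k(\supp\widehat{u_\nu})$ has diameter at most $C_0/K_1$. Hence
$$
|u_\nu(z)|^2\lesssim\int_W|u_\nu(z+K_1y)|^2(1+|y|)^{-3N}\ud y .
$$
Convolving with $w$ and summing in $\nu$,
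$$
|u|^2*w(z)\lesssim F_k(z):=\int_W(|u|^2*w)(z+K_1y)(1+|y|)^{-3N}\ud y .
$$
For $z\in B$ we have $F_k(z)\sim F_k(\pi_kz)$. Also
$$
K_1^{-(N-i)}\int_{W^\perp\cap B(0,NK_1)}F_k\lesssim|u|^2*w*w_{K_1}(0)\lesssim|u|^2*w_{K_1}(0).
$$
Now apply Lemma \ref{lem:BL} to the restrictions of $F_k$ to $W^i(s_k)^\perp\cap B(0,NK_1)$.
\end{proof}

\subsection{The broad $L^2$ estimate}
For a type with $\lambda_n=1$, define the scales
\begin{equation}\label{eq:Ri}
R_i:=\frac1{\lambda_i\kappa_{i+1}}=\prod_{L>i}\rho_L^{L-i+1},\qquad1\le i\le n .
\end{equation}
Thus $1=R_n\le\dots\le R_1\le\kappa_1^{-n}$. The next lemma shows that, at resolution $1/R_i$, the Fourier support of a sparse system lies on a Lipschitz graph of codimension $i$.

\begin{lemma}\label{lem:graph}
Let $\lambda_n=1$, and let $s,s'$ belong to a sparse set of diameter at most $\delta$. If $\zeta\in\Omega_D(s)$, $\zeta'\in\Omega_D(s')$ and $0\le j<i\le n-1$, then
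$$
|(\zeta-\zeta')_j(s')|\lesssim_DR_i^{-1}+\delta|\zeta-\zeta'| .
$$
\end{lemma}

\begin{proof}
We have $|\zeta'_j(s')|\le D\lambda_{i-1}$, and $\lambda_{i-1}=\lambda_i\kappa_i\le R_i^{-1}$. With $h=|s-s'|\le1$, \eqref{eq:taylor} gives
$$
|\zeta_j(s')|\lesssim\lambda_{i-1}+\max_{i\le l\le n+1}\lambda_lh^{l-i+1}.
$$
If $h\le\kappa_{i+1}$, the maximum equals $\lambda_ih\le R_i^{-1}$. Otherwise \eqref{eq:gap} holds with some $L\ge i+1$, and the maximum is attained at $l=L$. It is then at most $\lambda_Lh^2$, which is $O(h|\zeta-\zeta'|)$ by Lemma \ref{lem:geom} ii).
\end{proof}

For a measure $\mu$ let $\Delta(R):=\sup_zR^{-N}\mu(B(z,R))$.

\begin{proposition}\label{prop:L2}
Let $\lambda_n=1$, let $\mu$ be $n$-dimensional and let $\varepsilon>0$. Transverse $(\Lambda,D)$-systems satisfy
$$
\int\Br^2\ud\mu\lesssim\kappa_1^{-\varepsilon}\prod_{i=1}^n\Delta(R_i)^{1/N}\prod_{k=1}^m\|\bu^k\|_2^{2/m}.
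$$
\end{proposition}

\begin{proof}
Let $K_1$ be a large integer and $\delta=1/K_1$. By Lemma \ref{lem:geom} iii) and the triangle inequality, we may assume that each index set is sparse and has diameter at most $\delta$. This costs a constant depending on $K_1$. Then $\|u^k\|_2=\|\bu^k\|_2$. Choose a point $s_k$ in the $k$-th index set.

For $s'$ in that index set and $j\le n$ we have $|v^{(j)}(s')-v_\circ^{(j)}(s_k)|\lesssim\delta$. So Lemma \ref{lem:graph} shows that, for each $1\le i\le n-1$, the projection $\Pi_k$ onto $W^i(s_k)$ satisfies
$$
|\Pi_k(\zeta-\zeta')|\lesssim_DR_i^{-1}+\delta|\zeta-\zeta'|,\qquad\zeta,\zeta'\in\supp\widehat{u^k}.
$$
Lemma \ref{lem:step} therefore applies whenever $K_1R\le R_i$, with $C_1$ independent of $K_1$. Choose $K_1$ so that $C_1\le K_1^{\varepsilon/n}$.

Let $R_i^*$ be the largest integer power of $K_1$ not exceeding $R_i$, and let $\mathcal B_i$ be the standard grid of cubes of side $R_i^*$. Iterating Lemma \ref{lem:step},
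\begin{equation}\label{eq:inflate}
\Big(\frac1{|B|}\int_BG_{R^*_{i+1}}^{r_i}\Big)^{1/r_i}\lesssim\Big(\frac{R_i^*}{R_{i+1}^*}\Big)^{\varepsilon/n}\inf_BG_{R_i^*},\qquad B\in\mathcal B_i .
\end{equation}

Let $\mu_i$ be the function equal to $\mu(B)/|B|$ on each $B\in\mathcal B_i$. Then $\mu_i\lesssim\Delta(R_i)$, and $\mu_i$ is the average of $\mu_{i+1}$ on each cube of $\mathcal B_i$. Put
$$
X_i:=\int\mu_i^{i/N}G_{R_i^*}.
$$
Since $u^k$ has Fourier support in a ball of radius $O(1)$, we have $\Br^2\lesssim G_1$. As $\mu_n\lesssim1$, it follows that $\int\Br^2\ud\mu\lesssim X_n$.

Next, $\mu_{i+1}^{(i+1)/N}\lesssim\Delta(R_{i+1})^{1/N}\mu_{i+1}^{i/N}$. On each $B\in\mathcal B_i$, apply H\"older's inequality with the exponents $N/i$ and $r_i$, and then \eqref{eq:inflate}. This gives
$$
X_{i+1}\lesssim\Delta(R_{i+1})^{1/N}\Big(\frac{R_i^*}{R_{i+1}^*}\Big)^{\varepsilon/n}X_i,\qquad1\le i\le n-1 .
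$$
Finally, $X_1\lesssim\Delta(R_1)^{1/N}\prod_k\|u^k\|_2^{2/m}$ by H\"older's inequality. Combine these bounds and use $R_1\le\kappa_1^{-n}$.
\end{proof}

\subsection{Interpolation, one corner at a time}

\begin{proposition}\label{prop:interp}
Let $\mu$ be $n$-dimensional. Suppose that $H,b_2,\dots,b_n\ge0$ are such that
\begin{equation}\label{eq:hyp}
\prod_{i=1}^n\Delta(R_i)^{1/N}\le H\prod_{L=2}^n\rho_L^{-b_L}\quad\text{for every type with }\lambda_n=1 .
\end{equation}
Define
$$
\Gamma_L(r):=\begin{cases}\dfrac r2-1-\dfrac{p_L-r}{p_L-2}\,b_L&\text{ if }\quad2\le r\le p_L,\\[8pt] r-1-\dfrac{p_L}2&\text{ if }\quad r\ge p_L.\end{cases}
$$
Let $2\le r<\infty$ and $\varepsilon>0$. If $\lambda_n=1$, then transverse $(\Lambda,D)$-systems satisfy
\begin{equation}\label{eq:interp}
\int\Br^r\ud\mu\lesssim\kappa_1^{-\varepsilon}H\prod_{L=2}^n\rho_L^{\Gamma_L(r)}\prod_{k=1}^m\|\bu^k\|_r^{r/m}.
\end{equation}
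Here $\delta$ may also depend on $r$.
\end{proposition}

\begin{proof}
We induct on the number of corners, for all $r$, $D$ and $\varepsilon$ at once. If there are no corners, each system has $O(1)$ members, with Fourier support in a ball of radius $O(1)$. Then $\int|u^k|^r\ud\mu\lesssim\Delta(1)\|\bu^k\|_r^r$. Moreover, $\Delta(1)\le\Delta(1)^{n/N}\le H$ by \eqref{eq:hyp}. So \eqref{eq:interp} follows from H\"older's inequality.

Otherwise, let $L$ be the smallest corner. For $r\ge p_L$, Lemma \ref{lem:dec} replaces the systems by transverse systems of type $\Lambda'$ with the same sums. The induction hypothesis for $\Lambda'$ then gives \eqref{eq:interp}. For $r=2$, \eqref{eq:interp} is Proposition \ref{prop:L2} combined with \eqref{eq:hyp}.

For $2<r<p_L$ we interpolate. Define $\Phi_s$ by
$$
\widehat{\Phi_s}(\zeta):=\prod_{j=0}^n\eta\Big(\frac{\zeta_j(s)}{D\lambda_j}\Big)\prod_{l\text{ a corner}}\Big(1-\eta\Big(\frac{2D\zeta_l(s)}{\lambda_l}\Big)\Big).
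$$
This function equals $1$ on $\Omega_D(s)$ and is supported in $\Omega_{2D}(s)$, and $\|\Phi_s\|_1\lesssim1$. Let $\cS_1,\dots,\cS_m$ be the index sets, and consider the $m$-linear operator
$$
\big((g^1_s)_{s\in\cS_1},\dots,(g^m_s)_{s\in\cS_m}\big)\longmapsto\prod_{k=1}^m\sum_{s\in\cS_k}\Phi_s*g^k_s .
$$
The two cases already proved, with $2D$ in place of $D$, bound this operator from $\prod_k\ell^r(L^r)$ to $L^{r/m}(\mu)$ for $r=2$ and $r=p_L$. We apply multilinear complex interpolation, which is valid for target exponents below $1$; see \cite{GM}. Each corner $l$ satisfies $l\ge L$, so $\Gamma_l$ is affine on $[2,p_L]$. The interpolated bound, applied with $g^k_s=u^k_s$, is therefore \eqref{eq:interp}.
\end{proof}

\subsection{The two vertices}

\begin{proposition}\label{prop:broad}
Let $(1/p,1/q)\in\{Q_1,Q_2\}$, let $\mu$ be $n$-dimensional and let $\varepsilon>0$. Transverse $(\Lambda,D)$-systems satisfy
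$$
\|\Br\|_{L^{q,\infty}(\mu)}\lesssim\kappa_1^{-1-\varepsilon}\lambda_0^{N/p-n/q}\prod_{k=1}^m\|\bu^k\|_p^{1/m}.
$$
\end{proposition}

\begin{proof}
The inequality is invariant under isotropic dilations, if $\mu$ is renormalised so that it remains $n$-dimensional. So we may assume $\lambda_n=1$. Let $e:=N-np/q$, which equals $1$ at $Q_1$ and $2$ at $Q_2$. Let $E\subseteq\{\Br>\alpha\}$ have finite measure $M=\mu(E)>0$. The restriction $\mu|_E$ satisfies
\begin{equation}\label{eq:Delta}
\Delta(R)\le\min\{R^{-1},MR^{-N}\}.
\end{equation}
We will show that $\mu|_E$ satisfies \eqref{eq:hyp} with $H=M^{1-p/q}$ and with exponents $b_L$ for which
\begin{equation}\label{eq:goal}
\Gamma_L(p)\le p-eL,\qquad2\le L\le n .
\end{equation}
Proposition \ref{prop:interp} and \eqref{eq:rho} then give
$$
\alpha^pM\lesssim M^{1-p/q}\kappa_1^{-p-\varepsilon}\lambda_0^{e}\prod_k\|\bu^k\|_p^{p/m},
$$
which is the claim. If $p\ge p_L$, then \eqref{eq:goal} follows from $1+p_L/2\ge2L$. So we only need to check it when $p\le p_L$. We note from \eqref{eq:Ri} that
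$$
\prod_{i=1}^nR_i=\prod_{L=2}^n\rho_L^{(p_L-2)/2}.
$$

\subsubsection*{The vertex $Q_1$} Here $p=q=n$. The bound $\Delta(R_i)\le R_i^{-1}$ gives \eqref{eq:hyp} with $H=1$ and $b_L=(p_L-2)/(2N)$. For $n\le p_L$,
$$
n-L-\Gamma_L(n)=\frac n2+1-L+\frac{p_L-n}{2N}=\frac{(N-L)^2+L+1}{2N}>0 .
$$

\subsubsection*{The vertex $Q_2$} Here $p=(3n-1)/2$ and $1-p/q=1/n$. From \eqref{eq:Delta} we take
$$
\Delta(R_1)\le MR_1^{-N},\qquad\Delta(R_2)\le M^{1/n}R_2^{-2},\qquad\Delta(R_i)\le R_i^{-1}\ \text{ for }i\ge3 .
$$
The second of these is a geometric mean of the two bounds in \eqref{eq:Delta}. We obtain \eqref{eq:hyp} with $H=M^{1/n}$ and
$$
b_2=2,\qquad b_L=\frac{p_L-2}{2N}+L-\frac1N\quad\text{for }L\ge3 .
$$
Then $\Gamma_2(r)=r-4$ for all $r$, which is \eqref{eq:goal} for $L=2$.

For $3\le L\le n$, write $2b_L=2L+(L-2)y$, where
$$
y:=\frac{L^2+L-4}{N(L-2)}.
$$
Using $p_L-2=(L-1)(L+2)$, one finds that \eqref{eq:goal} is equivalent to
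$$
(p-2)(L+1-y)\ge(L-1)(L+2)(2-y).
$$
Since $N\ge L+1\ge4$, we have $y\le2$. So it suffices to prove
\begin{equation}\label{eq:last}
p-2\ge(L+2)(2-y).
\end{equation}
As $y\ge(L+3)/N$, the right-hand side is at most $(L+2)(2N-L-3)/N$. Two integers with sum $2N-1$ have product at most $N(N-1)$, so this is at most $n$. For $n\ge5$ we have $p-2\ge n$, and \eqref{eq:last} follows. In the remaining cases $(n,L)=(3,3)$, $(4,3)$ and $(4,4)$, the inequality \eqref{eq:last} reads $2\ge0$, $7/2\ge2$ and $7/2\ge12/5$.
\end{proof}

\section{Rescaling}\label{sec:rescale}

We return to a fixed curve $v$ as in \S\ref{sec:initial}. For a system $\bu$ and an interval $I$, let $\bu_I$ be the subsystem indexed by $\cS\cap I$ and let $u_I$ be its sum. The two vertices lie on the line
\begin{equation}\label{eq:line}
1+\frac{n(n-1)}{2q}=\frac{n(n+1)}{2p},
\end{equation}
and on this line rescaling causes no loss.

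\begin{lemma}\label{lem:rescale}
Let $(1/p,1/q)\in\{Q_1,Q_2\}$, $D\ge1$, $K\ge2$ and $\varepsilon>0$. There is $\ell_0>0$ such that the following holds for all $(\Lambda,D)$-systems and all $n$-dimensional measures $\mu$.
\begin{enumerate}[i)]
\item Let $I\subseteq[-1,1]$ have length $2\ell$, where $\kappa_1\le\ell\le\ell_0$. If $I_1,\dots,I_m\subset I$ are intervals at mutual distances at least $\ell/K$, then
$$
\Big\|\prod_{k=1}^m|u_{I_k}|^{1/m}\Big\|_{L^{q,\infty}(\mu)}\lesssim\kappa_1^{-1-\varepsilon}\lambda_0^{N/p-n/q}\|\bu_I\|_p .
$$
\item For each $s\in\cS$, we have $\|u_s\|_{L^q(\mu)}\lesssim\kappa_1^{-1}\lambda_0^{N/p-n/q}\|u_s\|_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $s_0$ and $0<\ell\le1$, let $T$ be the linear map with $Te_j=\ell^jv^{(j)}(s_0)$ for $0\le j\le n$, where $e_0,\dots,e_n$ is the standard basis. Put $\tilde u_s=u_s\circ T$ and $\tilde\mu(E)=\mu(TE)$.

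The image under $T$ of a ball of radius $R$ is covered by $O(\ell^{-n(n-1)/2})$ balls of radius $R\ell^{n-1}$. Hence $\tilde\mu$ is $O(\ell^{n(n-1)/2})$ times an $n$-dimensional measure. Also $\|\tilde u_s\|_p\sim\ell^{-n(n+1)/(2p)}\|u_s\|_p$. By \eqref{eq:line}, an $L^p\to L^{q,\infty}$ or $L^p\to L^q$ bound for the rescaled functions and all $n$-dimensional measures transfers to the original ones with the factor
$$
\ell^{\frac{n(n-1)}{2q}-\frac{n(n+1)}{2p}}=\ell^{-1}.
$$

For ii), take $s_0=s$ and $\ell=\kappa_1$. Since $\kappa_1^j\lambda_j\le\lambda_0$, the function $\tilde u_s$ has Fourier support in a ball of radius $O(\lambda_0)$. Now apply \eqref{eq:bern}.

For i), let $s_0$ be the centre of $I$ and put $\tilde v(x)=T^{-1}v(s_0+\ell x)$. Then $\tilde v^{(j)}(0)=e_j$ for $j\le n$, and $|\tilde v^{(n+1)}|\lesssim\ell$. So $\|\tilde v-v_\circ\|_{C^{n+1}}\le\delta$ if $\ell_0$ is small. The frequency $\zeta$ is mapped to $T^*\zeta$, and
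$$
\langle T^*\zeta,\tilde v^{(j)}(x)\rangle=\ell^j\zeta_j(s_0+\ell x).
$$
Define a type $\tilde\Lambda$ by $\tilde\lambda_0=\lambda_0$ and $\tilde\kappa_j=\min\{\kappa_j/\ell,1\}$. Then $\ell^j\lambda_j\le\tilde\lambda_j$ for all $j$. Equality holds at the corners of $\tilde\Lambda$, and these are corners of $\Lambda$. Thus the rescaled families $\bu_{I_k}$, indexed by $(s-s_0)/\ell$, are transverse $(\tilde\Lambda,D)$-systems for $\tilde v$. Proposition \ref{prop:broad} gives the claim, since $\ell^{-1}\tilde\kappa_1^{-1-\varepsilon}\le\kappa_1^{-1-\varepsilon}$.
\end{proof}

\section{Proof of Theorems \ref{thm:Lp}, \ref{thm:LpLq} and \ref{thm:measure}}\label{sec:proof}

\subsection*{Broad-narrow analysis}
We first prove Theorem \ref{thm:key}. Choose an integer $K$ with $2m+1\le K^\varepsilon$, and let $\ell_0$ be as in Lemma \ref{lem:rescale}. Let $\mathcal I_0$ be a partition of $[-1,1]$ into $O(1)$ equal intervals of length at most $2\ell_0$. Obtain $\mathcal I_{j+1}$ from $\mathcal I_j$ by dividing each interval into $K$ equal parts, its \emph{children}. For $I\in\mathcal I_j$, let
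$$
\Br_I:=\max_{I_1,\dots,I_m}\prod_{k=1}^m|u_{I_k}|^{1/m},
$$
where $I_1,\dots,I_m$ are distinct and pairwise non-adjacent children of $I$. At every point,
\begin{equation}\label{eq:BG}
|u_I|\le(2m+1)\max_{I'}|u_{I'}|+K^2\,\Br_I,
\end{equation}
where $I'$ ranges over the children of $I$. Indeed, call a child significant if it contributes at least $K^{-1}\max_{I'}|u_{I'}|$. If fewer than $2m$ children are significant, the first term bounds $|u_I|$. Otherwise $m$ significant children are pairwise non-adjacent, and the second term does.

Let $J\ge0$ be the first index for which the intervals of $\mathcal I_J$ are shorter than $2\kappa_1$. Each of them contains $O(1)$ points of $\cS$, and $(2m+1)^J\lesssim\kappa_1^{-\varepsilon}$. Iterating \eqref{eq:BG},
$$
|u|\lesssim\kappa_1^{-\varepsilon}\Big(\max_{s\in\cS}|u_s|+\sum_{j<J}\max_{I\in\mathcal I_j}\Br_I\Big).
$$
By Lemma \ref{lem:rescale} i) and $p\le q$,
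$$
\Big\|\max_{I\in\mathcal I_j}\Br_I\Big\|_{L^{q,\infty}(\mu)}\le\Big(\sum_{I\in\mathcal I_j}\|\Br_I\|^q_{L^{q,\infty}(\mu)}\Big)^{1/q}\lesssim\kappa_1^{-1-\varepsilon}\lambda_0^{N/p-n/q}\|\bu\|_p .
$$
Lemma \ref{lem:rescale} ii) gives the same bound for $\max_s|u_s|$. The space $L^{q,\infty}(\mu)$ is normable and $J\lesssim\log(2/\kappa_1)$. As $\varepsilon$ is arbitrary, Theorem \ref{thm:key} follows. \qed

\subsection*{Proof of Theorem \ref{thm:measure}}
Let $\mathcal T f(x,t)=A_tP_\lambda f(x)$ and apply Proposition \ref{prop:decomp}. The measure $\mu$ gives mass $O(1)$ to the product of a unit cube with $[1,2]$. So the error term has $L^q(\mu)$ norm $O(\lambda^{-1}\|f\|_p)$ whenever $p\le q$.

For the other terms $\kappa_1^{-1}\lesssim\lambda$. Theorem \ref{thm:key} and \eqref{eq:pieces} give, for every $\varepsilon>0$,
$$
\|\mathcal Tf\|_{L^{q,\infty}(\mu)}\lesssim\lambda^\varepsilon\|f\|_p,\qquad(1/p,1/q)\in\{Q_1,Q_2\}.
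$$
Similarly, \eqref{eq:bern}, Corollary \ref{cor:dec} and \eqref{eq:pieces} give
$$
\|\mathcal Tf\|_{L^r(\mu)}\lesssim\lambda^{-1/r+\varepsilon}\|f\|_r,\qquad r=p_n .
$$
Finally, $\|\mathcal Tf\|_\infty\lesssim\|f\|_\infty$. Marcinkiewicz interpolation along the diagonal gives the theorem for $n<p=q<\infty$. Interpolating these estimates with the one at $Q_2$ gives the interior of $\mathfrak T_n$. (On the horizontal line through $Q_2$, use the Riesz--Thorin theorem between nearby interior points.) \qed

\subsection*{The maximal estimates}
Given a measurable function $t:\R^n\to[1,2]$, the image of Lebesgue measure under $x\mapsto(x,t(x))$ is a fixed multiple of an $n$-dimensional measure. So Theorem \ref{thm:measure} implies
\begin{equation}\label{eq:max}
\|M_\gamma^{\mathrm{loc}}P_\lambda f\|_q\lesssim\lambda^{-\sigma}\|f\|_p
\end{equation}
in the same range. The frequencies $|\xi|\lesssim1$ contribute $O(|f|*(1+|\cdot|)^{-n-1})$. Summing over dyadic $\lambda$ proves the positive part of Theorem \ref{thm:LpLq}.

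Now let $n<p<\infty$. For $2^k\le t\le2^{k+1}$, the frequencies $|\xi|\lesssim2^{-k}$ are controlled by the Hardy--Littlewood maximal function. Let $\tilde P_\lambda$ be a slightly wider projection with $P_\lambda\tilde P_\lambda=P_\lambda$. By scaling and \eqref{eq:max},
$$
\Big\|\sup_{k\in\Z}\sup_{2^k\le t\le2^{k+1}}|A_tP_{2^{-k}\lambda}f|\Big\|_p^p\lesssim\lambda^{-\sigma p}\sum_{k\in\Z}\|\tilde P_{2^{-k}\lambda}f\|_p^p\lesssim\lambda^{-\sigma p}\|f\|_p^p,
$$
where the last step uses $p\ge2$. Summing over dyadic $\lambda\ge1$ shows that $M_\gamma$ is bounded on $L^p$. The case $p=\infty$ is trivial.

\subsection*{Necessary conditions}
The following examples are the usual ones; compare \cite{Schlag,KLO2,BDH}. If the Wronskian $\det(\gamma,\gamma',\dots,\gamma^{(n-1)})$ vanished on an interval, the components of $\gamma$ would be linearly dependent on a subinterval. This contradicts non-degeneracy. So there are $s_0$ with $\chi(s_0)>0$ and a unit vector $\omega$, orthogonal to $\gamma'(s_0),\dots,\gamma^{(n-1)}(s_0)$, such that $\omega\cdot\gamma(s_0)\neq0$.

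Let $f(y)=|\omega\cdot y|^{-1/n}\big|\log|\omega\cdot y|\big|^{-1}$ for $|y|\le1/2$, and let $f=0$ elsewhere. Then $f\in L^p$ for $p\le n$. For $x$ near $\frac32\gamma(s_0)$, choose $t$ with $\omega\cdot(x-t\gamma(s_0))=0$. Then $|\omega\cdot(x-t\gamma(s))|\sim|s-s_0|^n$ near $s_0$, so $A_tf(x)=\infty$. This completes the proof of Theorem \ref{thm:Lp}.

Suppose now that $M^{\mathrm{loc}}_\gamma$ maps $L^p$ to $L^q$. Translation invariance forces $p\le q$. If $f$ is the indicator function of the $\ell$-neighbourhood of $-\gamma([-1,1])$, then $A_1f\gtrsim1$ on $B(0,\ell)$. Letting $\ell\to0$ gives $(n-1)/p\le n/q$.

Finally, let $\mathcal P=\{\sum_{j=1}^ny_j\gamma^{(j)}(s_0):|y_j|\le\ell^j\}$ and let $f$ be the indicator function of $C\mathcal P$, for a large constant $C$. Then $A_tf\gtrsim\ell$ on $t\gamma(s_0)+\mathcal P$. Since $\omega\cdot\gamma(s_0)\ne0$, the union of these sets over $1\le t\le2$ has measure $\gtrsim\ell^{-n}|\mathcal P|\sim\ell^{n(n-1)/2}$. Letting $\ell\to0$ gives
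$$
\frac{n(n+1)}{2p}\le1+\frac{n(n-1)}{2q}.
$$
These three inequalities define $\mathfrak T_n$, which completes the proof of Theorem \ref{thm:LpLq}. \qed

\end{document}
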